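\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{warning}[theorem]{Warning}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\hX}{\widehat{\mathcal X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Spec}{Spec}
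\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\nonab}{nonab}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Spectral Networks and Cluster Coordinates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaiotto, Moore and Neitzke conjectured that the coordinates obtained by non-abelianization along a spectral network belong to the cluster atlas of Fock and Goncharov. We prove this in every rank, on every hyperbolic surface with at least two punctures (all regular), for every network that is compatible with an embedded exact Lagrangian multisection.

We show that a WKB network is of this kind, and is finite away from the punctures, when its spectral curve carries no string web. Here webs are allowed to be measures. Such curves form a non-empty open subset of the Hitchin base in every rank. In rank two they are the saddle-free curves. In higher rank they need not be dense.
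\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a punctured Riemann surface and $\pi:\Sigma\to X$ an $n$-fold branched cover. A spectral network on $X$ turns a rank one local system on $\Sigma$ into a rank $n$ local system on $X$, with an invariant flag at each puncture. This is the non-abelianization map of Gaiotto--Moore--Neitzke \cite{GMN}, which Ionita and Morrissey \cite{IM} extended to all reductive groups. The holonomies $X_\gamma$ of the rank one system are meant to serve as coordinates on the moduli space $\cX$ of framed local systems.

The space $\cX$ has a second supply of coordinates. This is the cluster atlas of Fock and Goncharov \cite{FG}, generated by mutation from charts attached to ideal triangulations. The \emph{cluster conjecture} of \cite[\S10.8]{GMN} says that coordinates of the first kind are of the second kind.

For $n=2$ a network determines a triangulation, and the conjecture is known \cite{GMNwkb,HN}. For $n>2$ the comparison has been made for networks designed to match a known chart: the minimal networks of \cite{GMNsnakes} (see also \cite{CL}), and the networks of Demazure weaves \cite{CN}. A general network comes with no triangulation. Moving in the Hitchin base towards a known network does not help, since the path may cross infinitely many walls \cite{wild}. In this paper we find a different path, which passes through only finitely many mutations.

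\subsection{Exact Networks}

Let $f$ be a real function on $\Sigma$, with local branches $f_1,\dots,f_n$ on $X$, such that the graph of $df$ is embedded in $T^*X$. We call a network \emph{exact} if there is such an $f$ with $f_i>f_j$ along every line labelled $ij$. Definition \ref{def:exact} gives the local models at branch points and punctures. The motivating examples are the networks of gradient lines of the functions $f_i-f_j$ studied by Casals and Nho \cite{CN}. We allow networks to contain oriented cycles.

\begin{theorem}[Theorem \ref{thm:exact}]
Let $\cW$ be an exact spectral network for $\pi:\Sigma\to X$. Then non-abelianization along $\cW$ is injective and birational. There are a seed $(x_k)$ in the Fock--Goncharov atlas for $PGL(n)$, a basis $(\gamma_k)$ of $\ker\big(\pi_*:H_1(\Sigma,\Z)\to H_1(X,\Z)\big)$ and constants $c_k\in\C^*$ such that
\[
\nonab^*x_k=c_kX_{\gamma_k}\qquad\text{for all }k.
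\]
\end{theorem}

\subsection{WKB Networks}

The networks of most interest come from a spectral curve, with its tautological form $\lambda$. The form $\re\lambda$ is rarely exact, so it does not supply a function $f$. We show that the obstruction to finding a function which increases along all trajectories is a \emph{measured web} (Definition \ref{def:web}). The finite string webs of \cite[\S3.1]{GMN}, which represent BPS states and cause the coordinates to jump, are examples. We call a point of the Hitchin base \emph{web-free} if its curve carries no measured web.

\begin{theorem}[Theorem \ref{thm:wkb}, Propositions \ref{prop:duality} and \ref{prop:nonempty}]
For every $n$ and $X$, the web-free points form a non-empty open subset of the Hitchin base. Let $a$ be web-free, and suppose that no Stokes line of $a$ runs into a branch point. Then the WKB network of $a$ is finite outside small discs around the punctures, and its non-abelianization map is a cluster chart.
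\end{theorem}

The supposition on Stokes lines excludes only countably many points of each circle $e^{i\vartheta}a$. Earlier general existence theorems for WKB networks \cite{Kuw,CN} give finiteness only below each mass cutoff. Some restriction on $a$ is needed: Proposition \ref{prop:notdense} shows that in higher rank the construction of the network can fail to terminate on an open set. It also disproves the density conjecture of \cite[\S4.3]{IM}.

\begin{warning}
We do not prove that every finite WKB network is exact. The cluster conjecture remains open for finite networks that are not exact, if there are any. We treat only type $A$ and regular punctures.
\end{warning}

\subsection{Configurations of Flags}

Off the network, the non-abelianized local system is a sum of lines. Ordering these lines by $f$ gives a flag, and exactness says that the Stokes factors preserve it. We record these flags, weighted by $f$, at the vertices of a graph on which each vertex lies between two of its neighbours. Each weighted flag is then a nonlinear average of two others. The whole configuration is thus the fixed point of a contraction, and this contraction makes sense for every framed local system.

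We deform the contraction until each flag is simply copied from a puncture. The final configuration gives a Fock--Goncharov chart. A maximum principle shows that every intermediate configuration gives a toric chart, and we prove that consecutive charts differ by cluster mutations.

Several ingredients have precedents. Our elementary configurations are dual to the weaves of Casals--Zaslow \cite{CZ}. Lemma \ref{lem:choices} is a version of the fact that Demazure weaves are connected by mutations \cite{CGGS}, which underlies \cite{CGGLSS}. The name T-graph is from Kenyon--Sheffield \cite{KS}, and this use of a discrete maximum principle goes back to Tutte \cite{Tut}. The metric on weighted flags is that of Goldman--Iwahori \cite{GI}. We recognize mutations by their divisors, following Gross--Hacking--Keel \cite{GHK}. Proposition \ref{prop:duality} follows Sullivan's use of the Hahn--Banach theorem \cite{Sul}. The widely separated sheets in Proposition \ref{prop:nonempty} resemble the degeneration used in \cite{ANXZ}.

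\subsection{Outline}

Section \ref{sec:cluster} recalls the cluster atlas and gives a criterion for a change of chart to be a mutation. Section \ref{sec:flags} attaches charts to configurations of flags, and Section \ref{sec:moves} studies local changes of a configuration. Section \ref{sec:deform} carries out the deformation. Section \ref{sec:exact} applies it to exact networks, and Section \ref{sec:wkb} to WKB networks.

\subsection{Conventions and Notation}
\begin{itemize}
\item $X=X^c\setminus D$, where $X^c$ is a compact connected Riemann surface and $D$ is finite. We assume $|D|\ge2$ and $\chi:=\chi(X)<0$.
\item $n\ge2$ is the rank, and $N=n(n-1)/2$.
\item All branched covers have exactly one ramification point, of order two, over each branch point. They are trivial near the punctures.
\item $\Loc^{-1}(\Sigma)$ is the variety of isomorphism classes of rank one local systems on the complement of the ramification points, with monodromy $-1$ around each of them. It is a torsor for $H^1(\Sigma,\C^*)$. The holonomy $X_\gamma$ along $\gamma\in H_1(\Sigma,\Z)$ is defined up to sign.
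\item We write $f_{ij}=f_i-f_j$. Labels of sheets are always continued along the path under discussion.
\end{itemize}

\section{Framed Local Systems and the Cluster Atlas}\label{sec:cluster}

A \textbf{framing} of a local system on $X$ is a flat flag near each puncture. Let $\hX$ and $\cX$ be the stacks of framed $GL(n)$- and $PGL(n)$-local systems. Since $\pi_1(X)$ is free, the points of $\cX$ are the orbits of $H^1(X,\C^*)$ on the points of $\hX$. The part of $\hX$ where each peripheral monodromy has distinct eigenvalues is irreducible \cite{FG}, of dimension $-n^2\chi$, with generic automorphism group $\C^*$. The words dense and generic refer to this part. Let $\widehat K\supset K$ be the fields of rational functions on $\hX$ and $\cX$.

The ring $\cO(\cX)$ contains the invariant functions of the monodromy and the ratios of consecutive peripheral eigenvalues. These determine an irreducible framed local system with distinct peripheral eigenvalues up to finitely many choices, and a generic one uniquely. In particular $K$ is the fraction field of $\cO(\cX)$.

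\begin{definition}
A \textbf{chart} of $K$ is a subgroup $\Lambda=\{cx_1^{m_1}\cdots x_r^{m_r}\}\subset K^*$, with $c\in\C^*$ and $m_i\in\Z$, where the $x_i$ are algebraically independent generators of $K$. We write $\C[\Lambda]$ for its linear span. Charts of $\widehat K$ are defined in the same way.
\end{definition}

A birational homomorphism of tori is an isomorphism. Hence:

\begin{lemma}\label{lem:sub}
A subgroup of a chart which contains $\C^*$ and generates the field is the whole chart.
\end{lemma}

\begin{theorem}[Fock--Goncharov {\cite[\S\S9--10]{FG}}]
Each ideal triangulation without self-folded triangles determines a seed $(x_k,\varepsilon_{ik})$ in $K$, and these seeds are mutation equivalent. The torus of such a seed parametrizes the framed local systems for which the flags $A,B,C$ at the corners of each triangle satisfy $A^a\oplus B^b\oplus C^c=\C^n$ whenever $a+b+c=n$.
\end{theorem}

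A \textbf{cluster chart} is the chart of any seed in this mutation class. Mutation at $k$ replaces $\Lambda$ by
\[
\mu_k\Lambda=\{x(1+x_k)^{-v_k(x)}:x\in\Lambda\},
\]
where $v_k:\Lambda/\C^*\to\Z$ is the homomorphism with $v_k(x_i)=\varepsilon_{ik}$.

\begin{theorem}[Shen {\cite[Theorem 1.1, Lemma 2.2]{Shen}}]\label{thm:shen}
For every seed in this class, $\cO(\cX)=\C[\Lambda]\cap\bigcap_k\C[\mu_k\Lambda]$.
\end{theorem}

\begin{proposition}\label{prop:recognize}
Let $\Lambda$ be a cluster chart of rank $r$. Let $y\in\Lambda$ be non-constant, and let $v:\Lambda/\C^*\to\Z$ be a non-zero homomorphism with $v(y)=0$. Put $\Lambda'=\{x(1+y)^{-v(x)}:x\in\Lambda\}$. Suppose that $\cO(\cX)\subset\C[\Lambda']$, and that the restriction of $\cO(\cX)$ to each component of $\{y=-1\}\subset\Spec\C[\Lambda']$ has transcendence degree $r-1$. Then $\Lambda'=\mu_k\Lambda$ for some $k$.
\end{proposition}

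\begin{proof}
Let $\nu_k$ be the order of vanishing along $\{x_k=-1\}\subset\Spec\C[\mu_k\Lambda]$. Every other prime divisor of this torus is a prime divisor of $\Spec\C[\Lambda]$. By Theorem \ref{thm:shen}, $R=\cO(\cX)$ is a Krull domain, defined by the $\nu_k$ and the valuations of the prime divisors of $\Spec\C[\Lambda]$.

Let $E$ be a component of $\{y=-1\}\subset\Spec\C[\Lambda']$, with valuation $\nu$. By hypothesis its centre $\mathfrak p\subset R$ has height one. So $R_{\mathfrak p}$ is the valuation ring of $\nu$, and $\nu$ occurs in every defining family of $R$ \cite[Theorem 12.3]{Mat}. Since $\nu|_\Lambda=v\ne0$, it is not the valuation of a divisor of $\Spec\C[\Lambda]$. Thus $\nu=\nu_k$ for some $k$. It follows that $v=v_k$, that $x_k\in\Lambda'$, and that $x_k=-1$ on $E$.

Write $y=cy_0^m$ with $y_0$ primitive and $m\ge1$. Up to constants, the monomials that are constant on $E$ are the powers of $y_0$. So $x_k$ is a constant times $y_0^{\pm1}$, and $k$ does not depend on $E$. Hence $\{x_k=-1\}$ is the only component. This forces $m=1$ and $y=x_k^{\pm1}$, and so $\Lambda'=\mu_k\Lambda$.
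\end{proof}

\section{Configurations of Flags}\label{sec:flags}

\subsection{Pairs and Triples}

A basis \textbf{splits} a flag if each subspace of the flag is spanned by basis vectors. Any two flags $A,B$ are split by a common basis. This matches the graded lines of $A$ with those of $B$, by isomorphisms that do not depend on the basis. The underlying permutation is the \textbf{relative position}, and $\ell(A,B)$ is its number of inversions.

We call $A$ and $B$ \textbf{adjacent} if $\ell(A,B)\le1$. We say that $B$ is \textbf{between} $A$ and $C$ if no pair of lines is inverted both from $A$ to $B$ and from $B$ to $C$. Equivalently, $B$ lies on a minimal gallery from $A$ to $C$. Every basis splitting $A$ and $C$ then splits $B$.

A triple $A,B,B'$ with $B,B'$ adjacent is called \textbf{elementary}. Choose a basis splitting $A$ and $B$. Then $B'$ is obtained from $B$ by changing a line in a plane $V_2$ spanned by two basis vectors. If the three flags induce three distinct lines in $V_2$, we call the triple a \textbf{tripod}. Otherwise one basis splits all three flags, and we call the triple \textbf{flat}.

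\begin{lemma}\label{lem:triple}
Around a flat triangle, the graded lines have trivial monodromy. Around a tripod, two of them are exchanged and have monodromy $-1$ after two turns, and the others have trivial monodromy. In both cases the triple is determined up to isomorphism by this system of lines. The group $U_\Delta$ of automorphisms of the triple that act trivially on the lines is unipotent, of dimension
\[
N-\tfrac12\big(\ell(A,B)+\ell(B,B')+\ell(B',A)-\epsilon\big),
\]
where $\epsilon=1$ for a tripod and $\epsilon=0$ for a flat triple.
\end{lemma}

\begin{proof}
A flat triple is the direct sum of its lines. The roots of $U_\Delta$ are the pairs ordered alike by all three flags, and every other pair is inverted on exactly two sides.

A tripod is the sum of $n-2$ lines and a plane containing three distinct lines. Span these by vectors with $v_1+v_2+v_3=0$. Two turns around the triangle send $v_1$ successively to $-v_3$, $v_2$ and $-v_1$. We have $\ell(A,B)=\ell(A,B')$. The root of $V_2$ is inverted between $A$ and $B$, so the unipotent automorphisms of $(A,B)$ also preserve $B'$. Thus $\dim U_\Delta=N-\ell(A,B)$.
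\end{proof}

\subsection{Types and Weights}

A \textbf{cellulation} $\Gamma$ is a finite cell decomposition of $X^c$ that has the punctures among its vertices. The other vertices are \textbf{inner}. A \textbf{configuration} on $\Gamma$ is a framed local system with a flag $F_z$ in its fibre at each inner vertex $z$. At a puncture, $F_z$ denotes the framing.

The \textbf{type} of a configuration consists of $\Gamma$ and the relative positions along its edges. Let $\Gamma^\circ\subset X$ be the union of the edges with small punctured discs around $D$. The type determines an $n$-fold cover $\widetilde\Gamma\to\Gamma^\circ$. The graded lines form a rank one local system $\gr$ on $\widetilde\Gamma$. A type is \textbf{dominant} if the framed local systems that carry a configuration of this type are dense in $\hX$.

\begin{definition}
\textbf{Weights} for a type are real numbers $f_1(z)>\dots>f_n(z)$, attached to the successive graded lines at each vertex $z$. An ordered pair $ij$ of sheets is \textbf{positive} at $z$ if $f_{ij}(z)>0$. A type is \textbf{ascending} if it has weights with the following property: for every positive pair $ij$ at an inner vertex, there is an edge path from that vertex to a puncture along which $f_{ij}$ does not decrease.
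\end{definition}

A flag with weights defines a function
\begin{equation}\label{eq:h}
h\Big(\sum c_ie_i\Big)=\min\{f_i:c_i\ne0\}
\end{equation}
on non-zero vectors, where $(e_i)$ is any splitting basis.

\begin{lemma}\label{lem:rigid}
A framed local system carries at most one configuration of a given ascending type. In particular its automorphisms preserve that configuration.
\end{lemma}

\begin{proof}
Take two such configurations, give them the same weights, and let $h_z,h'_z$ be the resulting functions. Let $s$ be the maximum of $h_z(v)-h'_z(v)$ over all $z$ and $v\neq 0$. If the configurations differ, then $s>0$.

At a vertex $z$ where the maximum is attained, the identity induces maps $\gr_iF_z\to\gr_jF'_z$ for the pairs with $f_{ij}(z)=s$, and one of these is non-zero. Follow an ascending path for this pair. On its first edge $zy$, choose bases $(e_k)$ and $(e'_k)$ splitting the flags of the two configurations. The coefficient of $e'_j$ in $e_i$ is non-zero, so
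\[
s\ge h_y(e_i)-h'_y(e_i)\ge f_{ij}(y)\ge s .
\]
Hence the maximum is attained at $y$, and the map $\gr_iF_y\to\gr_jF'_y$ is non-zero. Continuing, we reach a puncture. There $h=h'$, which is a contradiction.
\end{proof}

\subsection{The Chart of an Elementary Type}

A type $\tau$ is \textbf{elementary} if all its faces are elementary triangles. The tripods are the faces with odd total $\ell$. The cover $\widetilde\Gamma$ extends to a cover $\Sigma_\tau\to X$ with one branch point in each tripod. By Lemma \ref{lem:triple}, $\gr$ extends to a point of $\Loc^{-1}(\Sigma_\tau)$.

\begin{proposition}\label{prop:chart}
Let $\tau$ be elementary, ascending and dominant. Then $\tau$ has exactly $-2N\chi$ tripods and $\Sigma_\tau$ is connected. There is an injective birational morphism
\[
\Psi_\tau:\Loc^{-1}(\Sigma_\tau)\longrightarrow\hX
\]
whose inverse is $\gr$.
\end{proposition}

\begin{proof}
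We describe all configurations with a given $\gr=\cL$. By Lemma \ref{lem:triple} we can choose a model for each face, depending algebraically on $\cL$: a triple of flags, with its graded lines identified with $\cL$. To glue the two models along an edge $e$, we need an isomorphism that matches the flags at both ends and induces the identity of $\cL$. In splitting bases these isomorphisms are the matrices
\[
1+\sum t_{e,ij}E_{ij},
\]
where the sum is over the $N-\ell(e)$ pairs that are positive at both ends of $e$. Any choice of the $t_{e,ij}$ gives a framed local system away from the inner vertices. Its monodromy $c_z$ around an inner vertex is unitriangular. We must solve the equations $(c_z)_{ij}=0$, one for each positive pair $(z,ij)$.

The entry $(c_z)_{ij}$ is a sum of two terms. One is linear, with unit coefficients, in the variables of the edges at $z$ that carry the pair $ij$. The other is a polynomial in the variables of edges at $z$ that carry pairs $kl$ with $f_{kl}(z)<f_{ij}(z)$.

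For each $(z,ij)$ choose a shortest ascending path, and single out the variable $t_{e,ij}$ of its first edge $e$. Order the pairs $(z,ij)$ by increasing $f_{ij}(z)$, and for equal values by decreasing length of this path. The pair at the other end of $e$ then comes later, or lies at a puncture. So the chosen variables are distinct. Each occurs linearly, with a unit coefficient, in its own equation, and otherwise occurs only in later equations. The system is triangular, and the variety of all solutions is
\[
S\cong\Loc^{-1}(\Sigma_\tau)\times\C^{m},\qquad m=\sum_e\big(N-\ell(e)\big)-N\cdot\#\{\text{inner vertices}\}.
\]

Let $b$ be the number of tripods, $c$ the number of components of $\Sigma_\tau$, and $U=\prod_\Delta U_\Delta$. Each edge occurs twice as a side of a face, so Lemma \ref{lem:triple} gives
\begin{equation}\label{eq:count}
m-\dim U=-N\chi-b/2 .
\end{equation}
By Lemma \ref{lem:rigid}, the fibres of $S\to\hX$ are the orbits of $\Aut(\cL)\ltimes U$, and the stabilizers are the automorphism groups of the framed local systems. As $S$ is irreducible and $\tau$ is dominant, the generic stabilizer is $\C^*$. Since $\dim\Loc^{-1}(\Sigma_\tau)=c-n\chi+b$, we obtain
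\[
1-n^2\chi=(c-n\chi+b)+m-(c+\dim U-1).
\]
With \eqref{eq:count} this gives $b=-2N\chi$ and $m=\dim U$.

A generic orbit has dimension $c+m-1$ and lies in $\C^m$, so $c=1$. Orbits of a unipotent group on an affine variety are closed. Hence for generic $\cL$ all of $\C^m$ is one orbit. We take $\Psi_\tau$ to be the restriction of $S\to\hX$ to $\Loc^{-1}(\Sigma_\tau)\times\{0\}$.
\end{proof}

Thus the holonomies of $\gr$ form a chart $\widehat\Lambda_\tau=\{cX_\gamma\}$ of $\widehat K$. Its invariants under $H^1(X,\C^*)$ form a chart of $K$,
\[
\Lambda_\tau=\{cX_\gamma:\pi_*\gamma=0\}.
\]
The proposition shows that $\cO(\cX)\subset\C[\Lambda_\tau]$, and that distinct points of $\Spec\C[\Lambda_\tau]$ give distinct points of $\cX$.

\section{Local Moves}\label{sec:moves}

\begin{convention}
Fix a point $\xi\in\hX(\C)$ that is generic over $\overline{\mathbb Q}$. In this section and the next, all configurations are configurations on $\xi$. Our constructions are defined over $\overline{\mathbb Q}$. So a type occurs on $\xi$ exactly when it is dominant, and an identity between holonomies at $\xi$ is an identity in $\widehat K$. We call an elementary ascending configuration \textbf{cluster} if its chart $\Lambda_\tau$ is a cluster chart.
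\end{convention}

\subsection{Flips}

\begin{lemma}\label{lem:flip}
Suppose two elementary ascending configurations differ by the flip of the diagonal in a quadrilateral $F_1F_2F_3F_4$, where $F_1,F_2$ are adjacent and $F_3,F_4$ are adjacent. If one is cluster, so is the other.
\end{lemma}

\begin{proof}
Let $\Lambda$ and $\Lambda'$ be the charts for the diagonals $13$ and $24$. By symmetry we may assume that $\Lambda$ is a cluster chart. By Proposition \ref{prop:chart}, both triangulations of the quadrilateral contain the same number of tripods. They also induce the same cover of its boundary. If the preimage of the quadrilateral is a union of discs, every cycle can be moved off the diagonal, and $\Lambda=\Lambda'$.

Otherwise each triangulation consists of two tripods that exchange the same two sheets. The preimage is then an annulus together with $n-2$ discs. Take a basis splitting $F_1$ and $F_3$. The two tripods on the diagonal $13$ have the same plane $V_2$. So all four flags are split by $V_2$ and the remaining basis vectors, and they induce four distinct lines $\C v_p\subset V_2$.

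Write $[pq]=v_p\wedge v_q$, and trivialize $V_2/\C v_p$ by wedging with $v_p$. Transport from the line at $p$ to the quotient at $q$ is multiplication by $\pm[pq]$. Up to sign, the holonomy around the suitably oriented core $\gamma$ of the annulus is
\[
y=\frac{[14][23]}{[12][34]}\in\Lambda .
\]
Each of the two lifts of the diagonal $13$ crosses the annulus once. Replace them by the lifts of the path $1,2,4,3$. By the Pl\"ucker relation,
\[
[13]=\frac{[12][34]}{[24]}\,(1+y).
\]
So $\Lambda'$ contains $x(1+y)^{-v(x)}$ for every $x\in\Lambda$, where $v(X_\delta)$ is the intersection number of $\delta$ with $\gamma$, for one choice of sign. By Lemma \ref{lem:sub} these elements make up $\Lambda'$. If $v=0$, then $\Lambda'=\Lambda$.

Suppose $v\ne0$. Then $\gamma$ is not in the rational span of the loops around the punctures of $\Sigma_\tau$. As $\Sigma_\tau$ is connected, $y$ and the $(n-1)|D|$ ratios of consecutive peripheral eigenvalues are multiplicatively independent modulo constants. So these ratios are algebraically independent on each component $E$ of $\{y=-1\}\subset\Spec\C[\Lambda']$. A proper sub-local system would impose a monomial relation on them. Hence a very general point of $E$ is irreducible, with distinct peripheral eigenvalues. Since $E$ injects into $\cX$, the ring $\cO(\cX)$ determines such a point up to finitely many choices. Proposition \ref{prop:recognize} now applies.
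\end{proof}

\subsection{Refinements}

\begin{construction}[Standard refinement]
Take an ascending configuration. Inside each face, alongside each side $xy$, insert a path $x=p_0,p_1,\dots,p_m=y$ with $m\ge3$. Give the new vertices flags such that consecutive flags are adjacent, and each $F_{p_k}$ is between $F_{p_{k-1}}$ and $F_y$. This is a minimal gallery with repetitions allowed. Join $p_1,\dots,p_{m-2}$ to $y$, which fills the region between the path and the side with flat triangles. Triangulate the remaining inner polygon by the diagonals from one of its vertices, the \textbf{apex}.
\end{construction}

The result is elementary. It is also ascending. To see this, give $p_k$ the weights $\epsilon^k(n,n-1,\dots,1)$ for small $\epsilon>0$. Every positive pair at $p_k$ is then positive, with a larger value, at $p_{k-1}$ or at $y$. The old vertices keep their ascending paths.

Suppose each apex is a corner $A$ of the original face. The triangles along the sides are flat. So the holonomies of the refinement are those of the closed paths built from $\widetilde\Gamma$ and the isomorphisms
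\begin{equation}\label{eq:cone}
\gr F_A\longrightarrow\gr F_{p_k}\longrightarrow\gr F_y .
\end{equation}
If $A$ is an end of the side $xy$, then \eqref{eq:cone} is either transport along that side or the identity.

\begin{lemma}\label{lem:choices}
If one standard refinement of an ascending configuration is cluster, then all are.
\end{lemma}

\begin{proof}
Let $q_0,q_1,\dots$ be the vertices of an inner polygon. To move the apex from $q_0$ to $q_1$, flip in the quadrilaterals $q_0q_1q_kq_{k+1}$ for $k=2,3,\dots$ in turn. All the intermediate configurations are elementary and ascending, so Lemma \ref{lem:flip} applies. To change the gallery along a side, first move the apex to an end of that side. The chart then does not depend on that gallery.
\end{proof}

We call an ascending configuration \textbf{cluster} if its standard refinements are. From now on we use the word only in this sense.

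\begin{lemma}\label{lem:moves}
Suppose two ascending configurations differ by one of the following moves:
\begin{enumerate}
\item adding a diagonal to a face;
\item inserting into an edge a vertex whose flag is between the flags at its ends;
\item contracting a forest in which each component contains exactly one puncture, and each edge joins equal flags.
\end{enumerate}
Then one is cluster if and only if the other is.
\end{lemma}

\begin{proof}
We choose refinements for which the isomorphisms \eqref{eq:cone} give the same holonomies. In (1), put the apex at the same end of the diagonal in the old face and in both new faces. In (2), use galleries through the new flag, and keep the apexes at old corners. In (3), use constant galleries along the contracted edges. No face loses all its sides, since $|D|\ge2$.
\end{proof}

\begin{proposition}\label{prop:base}
A configuration without inner vertices is cluster.
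\end{proposition}

\begin{proof}
All such configurations are ascending. By move (1) and its inverse we can remove monogons and bigons, triangulate, and flip edges. Ideal triangulations are connected by flips \cite{Hat}. So we may assume that $\Gamma$ is a triangulation without self-folded triangles.

In a triangle with flags $A,B,C$, put the apex at $A$. Choose a basis with $B^b=\langle e_1,\dots,e_b\rangle$ and $C^c=\langle e_n,\dots,e_{n-c+1}\rangle$. Use the gallery from $B$ to $C$ that moves $e_n$ to the first place, then $e_{n-1}$ to the second place, and so on. Every subspace in this gallery has the form $B^b\oplus C^c$. So on the whole Fock--Goncharov torus, $A$ is opposite to every flag of the gallery. The holonomies in $\Lambda_\tau$ are therefore invertible regular functions on that torus, that is, monomials. By Lemma \ref{lem:sub}, $\Lambda_\tau$ is the Fock--Goncharov chart.
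\end{proof}

\section{Deforming a Configuration}\label{sec:deform}

\begin{definition}
A \textbf{T-graph} is a cellulation without loops, together with a real function $H$ on its vertices and a choice of two edges $zx$ and $zy$ at each inner vertex $z$, such that $H(x)<H(z)<H(y)$. We call $x$ the \textbf{lower parent} and $y$ the \textbf{upper parent} of $z$.

A configuration on a T-graph is \textbf{monotone} if it has weights such that $f_{ij}(z)$ lies strictly between $f_{ij}(x)$ and $f_{ij}(y)$, for every inner vertex $z$ and all $i\ne j$.
\end{definition}

A monotone configuration is ascending, and in it $F_z$ is between $F_x$ and $F_y$. Following lower parents from any inner vertex leads to a puncture, and so does following upper parents.

\begin{theorem}\label{thm:monotone}
Every monotone configuration is cluster.
\end{theorem}

\subsection{Averages of Weighted Flags}

A \textbf{weighted flag} is a function of the form \eqref{eq:h}, where we now allow \textbf{ties} among the weights. It is the same as a decreasing real filtration $V_h^s=\{h\ge s\}\cup\{0\}$. These are the scale-invariant functions satisfying $h(v+w)\ge\min(h(v),h(w))$, so they form a complete space for the metric $\sup|h-h'|$. The weights, listed in order, depend continuously on $h$. If $h$ has no ties, then all weighted flags close to $h$ have the same underlying flag.

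An \textbf{average} is a smooth function $\phi(a,b)$ on $\R^2$ with $\phi_a,\phi_b\ge0$ and $\phi_a+\phi_b\le c$ for some $c<1$. It is \textbf{strict} if both derivatives are positive. Given $h$ and $h'$, choose a basis splitting both, and let $\phi(h,h')$ be the weighted flag in which $e_i$ has weight $\phi(h(e_i),h'(e_i))$. Its filtration is
\[
V^s_{\phi(h,h')}=\sum_{\phi(a,b)\ge s}V_h^a\cap V_{h'}^b .
\]
So $\phi(h,h')$ does not depend on the basis, and it is increasing in $h$ and $h'$. Also $\phi(h+r,h'+r)\le\phi(h,h')+cr$ for $r\ge0$. Hence $\phi$ contracts the maximum of the two distances by the factor $c$.

Fix weights at the punctures, and an average $\phi_z$ at each inner vertex of a T-graph. By the contraction principle, the system
\begin{equation}\label{eq:fixed}
h_z=\phi_z(h_x,h_y)
\end{equation}
has a unique solution, and this depends continuously on parameters. Here $h_x$ and $h_y$ are transported to $z$ along the chosen edges. If the averages are strict, the mean value theorem gives
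\begin{equation}\label{eq:max}
f_{ij}(z)=\alpha f_{ij}(x)+\beta f_{ij}(y),\qquad\alpha,\beta>0,\quad\alpha+\beta<1,
\end{equation}
where $\alpha,\beta$ depend on $z,i,j$. Thus each positive pair has a strictly larger value at one of the parents. In particular, a solution without ties is an ascending configuration.

\subsection{Crossing a Tie}

Suppose a solution for strict averages has a \textbf{simple tie}: two weights agree at one vertex $z$, and there are no other ties. By \eqref{eq:max}, the tied pair is ordered oppositely at the parents $x$ and $y$. Take a basis splitting $F_x$ and $F_y$. Breaking the tie as at $x$, or as at $y$, gives two flags $F^x$ and $F^y$ at $z$. We call the two resulting configurations the \textbf{resolutions} of the tie.

\begin{lemma}\label{lem:tie}
Both resolutions are ascending. If one is cluster, so is the other.
\end{lemma}

\begin{proof}
Stretch $z$ into an edge $z_xz_y$, with $x$ attached to $z_x$ and $y$ attached to $z_y$. Attach each of the other edges at $z$ to $z_x$ or to $z_y$, without crossings. Put $F^x$ at $z_x$ and $F^y$ at $z_y$, with weights
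\[
f(z_x)=(1-\epsilon)f(z)+\epsilon f(x),\qquad f(z_y)=(1-\epsilon)f(z)+\epsilon f(y).
\]

For small $\epsilon>0$ each such configuration is ascending. The strict inequalities at the other vertices persist. The formerly tied pair increases from $z_x$ to $x$, and its opposite increases from $z_y$ to $y$. Consider any other positive pair at $z$, and say its value at $x$ is at least its value at $y$. Then its value does not decrease from $z_y$ to $z_x$, and it increases from $z_x$ to $x$. The same inequalities show that both resolutions are ascending.

If all the other edges are attached to $z_x$, then $z_y$ is bivalent, and $F^y$ is between $F^x$ and $F_y$. This configuration differs from the resolution $F^x$ by move (2) of Lemma \ref{lem:moves}. The same holds with $x$ and $y$ exchanged. We pass from one extreme to the other one edge at a time. If $wz_x$ is next to the edge $z_xz_y$, add the diagonal $wz_y$ and then delete $wz_x$. These are instances of move (1).
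\end{proof}

\subsection{The Deformation}

\begin{proof}[Proof of Theorem \ref{thm:monotone}]
\emph{Step 1: the configuration solves \eqref{eq:fixed}.}
At an inner vertex $z$, let $a_i,b_i,c_i$ be the weights of the $i$th sheet at $x,y,z$. Monotonicity says that the numbers $b_i-a_i$ are distinct, and that the difference quotients of $c_i-a_i$ with respect to $b_i-a_i$ lie in $(0,1)$. For small $\eta>0$ the same holds for $c_i/(1-\eta)-a_i$. So there is a smooth $\psi$, with derivative in a compact subinterval of $(0,1)$, such that $\psi(b_i-a_i)=c_i/(1-\eta)-a_i$. Put
\[
\phi_z(a,b)=(1-\eta)\big(a+\psi(b-a)\big).
\]
This is an average whose derivatives are bounded away from zero. One basis splits $F_x$, $F_y$ and $F_z$, so $h_z=\phi_z(h_x,h_y)$.

\emph{Step 2: the end of the deformation.}
Consider the averages $(1-t)\phi_z+ta/2$ for $0\le t\le1$. At $t=1$ the solution has $h_z=h_x/2$. It has no ties, and each flag equals the flag of the lower parent. The edges to lower parents form a forest, and contracting it leaves no inner vertices. For $t_1<1$ close to $1$ the flags are the same, and the averages are strict. This configuration is cluster by Lemma \ref{lem:moves}(3) and Proposition \ref{prop:base}.

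\emph{Step 3: after a perturbation, all ties are simple.}
The weights of all these solutions lie in the interior of a compact interval $I$. Let $P$ be a finite dimensional space of compactly supported smooth functions on $\R^2$, whose restrictions to $I^2$ include all polynomials of degree less than $n$. Add a small $p_z\in P$ to the average at each $z$. For $0\le t\le t_1$ the averages remain strict and the weights remain inside $I$. The flags at $t=0$ and at $t=t_1$ do not change.

For a solution, let $k_z$ be the number of distinct weights at $z$. Let $k'_z\ge k_z$ be the number of distinct pairs $(f_i(x),f_i(y))$. Fix the pattern of ties at each vertex, and a matching of its sheets with those of its parents. There are finitely many such data.

For fixed data, the weights are $\sum k_z$ unknowns, and they satisfy $\sum k'_z$ scalar equations. Elements of $P$ take arbitrary values at any $n$ distinct points of $I^2$, so these equations are submersive in $p=(p_z)$. Hence the triples $(t,p,f)$ satisfying them form a manifold whose dimension exceeds that of the space of $p$ by
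\[
1-\sum_z(k'_z-k_z).
\]
If this number is negative, the projection to the space of $p$ has measure zero. So we can choose $p$ such that $\sum_z(k'_z-k_z)\le1$ for all $t\in[0,t_1]$.

Call $z$ exceptional if $k'_z>k_z$. There is at most one exceptional vertex. Suppose a vertex $z$ has a tie and is not exceptional. Then both its parents have ties. There are no ties at the punctures. So following lower parents from $z$ leads to an exceptional vertex with smaller $H$, and following upper parents leads to one with larger $H$. This is impossible. Hence at most one vertex $z$ has a tie. For it $k'_z=n$, so $k_z=n-1$ and the tie is simple.

\emph{Step 4: conclusion.}
Near a time without ties, the configuration is constant. Near a time with a simple tie at $z$, the flags at the other vertices are constant. The weighted flag $h_z$ is split by a fixed basis splitting $F_x$ and $F_y$. So each nearby solution is a resolution of the tie, or has a simple tie with the same resolutions.

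By Lemma \ref{lem:tie}, being cluster is a locally constant property of $t$, if at a tie we test it on either resolution. It holds at $t_1$, and therefore at $0$.
\end{proof}

\begin{remark}
This is the step that is special to type $A$. The averages act on each sheet separately, by the same function.
\end{remark}

\section{Exact Spectral Networks}\label{sec:exact}

\subsection{Networks and Generating Functions}

Let $\pi:\Sigma\to X$ be an $n$-fold branched cover. Choose disjoint closed discs $B_d$ around the punctures, containing no branch points, and an order on the sheets over each of them. Let $X'$ be the complement of their interiors.

We use only the following features of a finite spectral network $\cW$ and its non-abelianization map; see \cite[\S\S9--10]{GMN} and \cite[\S5.3]{IM}. The network is a finite set of compact arcs in $X'$, called lines, each labelled by an ordered pair $ij$ of sheets. Given $\cL\in\Loc^{-1}(\Sigma)$, one reglues $\pi_*\cL$ along each segment of an $ij$-line by a Stokes factor $1+u$, where $u:\cL_j\to\cL_i$ depends algebraically on $\cL$. The result extends over the joints and the branch points. If an $ij$-line meets $\partial B_d$, then $i$ precedes $j$. We prolong such lines to $d$, and the order on the sheets then gives a framing. This defines
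\[
\nonab:\Loc^{-1}(\Sigma)\longrightarrow\hX .
\]

\begin{definition}\label{def:exact}
A \textbf{generating function} is a smooth function $f:\Sigma\to\R$ with the following properties.
\begin{enumerate}
\item Away from the branch points, $df_i\ne df_j$ for $i\ne j$.
\item Near a ramification point, in holomorphic coordinates with $z=\pi(\zeta)=\zeta^2$, the function $f$ is the real part of a convergent series $c_0+c_2\zeta^2+c_3\zeta^3+\cdots$ with $c_3\ne0$. At the branch point, the differentials of $f$ on the other sheets differ from each other and from $\re(c_2\,dz)$.
\item Over $B_d$ we have $f_1>\dots>f_n$. In a coordinate $z$ near $d$ we have $f_i=\rho_i(C-|z|)$, with $C>0$ and $\rho_1>\dots>\rho_n$.
\end{enumerate}
A network is \textbf{exact} if there is a generating function with $f_{ij}>0$ along each $ij$-line, away from the branch points.
\end{definition}

The forms $\partial f_i$ are distinct away from the branch points. So $\prod_{i\ne j}(\partial f_i-\partial f_j)$ is a continuous $n(n-1)$-differential, with index $1$ at each branch point, index $-n(n-1)$ at each puncture, and no other zeros. There are therefore $-n(n-1)\chi$ branch points, and
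\begin{equation}\label{eq:euler}
\chi(\Sigma)=n^2\chi .
\end{equation}

\begin{lemma}\label{lem:tgraph}
Let $f$ be a generating function. There is a T-graph, with edges as short as we wish, such that:
\begin{itemize}
\item the edges avoid the branch points, and each face contains at most one branch point;
\item each $f_{ij}$ is strictly monotone along the path $xzy$ through any inner vertex $z$ and its parents;
\item the edges at the punctures are radial.
\end{itemize}
\end{lemma}

\begin{proof}
Since $|D|\ge2$, there is a Morse function $H$ on $X$ without local extrema, equal to a constant $\pm|z|$ near each puncture. We may assume that its saddles are not branch points. Call an arc \emph{good} if it avoids the branch points, and $H$ and all the $f_{ij}$ have non-zero derivative along it.

We first surround the branch points, saddles and punctures by good arcs. Near a branch point, one difference $f_{ij}$ has leading term $\re z^{3/2}$ after rescaling $z$. The other differences, and $H$, have differentials tending to non-zero limits. The function $\re z^{3/2}$ has non-zero derivative along the closed sides of the triangle whose vertices are the cube roots of unity. If we rotate this triangle slightly and shrink it, its sides become good. At a saddle, where $H$ is a constant plus $\re z^2$ in Morse coordinates, we do the same with the square on the fourth roots of unity. At a puncture we take three radial arcs. We join them cyclically by three disjoint spiral arcs, monotone in $|z|$, that end in their interiors. Call the regions enclosed in these ways special faces.

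The closure $Z$ of the complement of the special faces is compact. Near each of its points there are coordinates whose coordinate lines are good, since only finitely many directions must be avoided. Fix finitely many such charts covering $Z$, and draw grids in slightly smaller charts that still cover $Z$. There is a $\delta>0$, independent of the mesh, such that every grid line, side of a polygon and radial arc can be prolonged as a good arc to a distance $2\delta$ from each free end. Take the grids in general position, and so fine that $Z$ is cut into discs of diameter less than $\delta$. Delete the parts of the grids that lie inside special faces.

Now take in turn each end of an arc that is neither a puncture nor in the interior of another arc, and prolong it until it meets the graph. This happens within distance $\delta$, and by general position at an interior point of an arc. The polygons are convex, so no special face is entered. At the end, every inner vertex lies in the interior of a good arc. Subdivide the edges as finely as required. Choose the parents of each inner vertex to be its two neighbours on such an arc.
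\end{proof}

\subsection{The Cluster Conjecture for Exact Networks}

\begin{theorem}\label{thm:exact}
For an exact spectral network, $\nonab$ is injective and birational. Under it, the functions $cX_\gamma$ with $c\in\C^*$ and $\pi_*\gamma=0$ form a cluster chart.
\end{theorem}

\begin{proof}
Take a T-graph from Lemma \ref{lem:tgraph}. By compactness there is an $\epsilon>0$ such that $f_{ij}\ge\epsilon$ wherever an $ij$-line meets the graph. Subdivide until each $f_{ij}$ varies by less than $\epsilon/2$ on each edge. Use the values of $f$ at the vertices as weights, perturbed slightly to remove ties.

Let $E=\nonab(\cL)$. At each vertex $z$, order the lines $\cL_i$ by decreasing weight to get a flag $F_z$. A Stokes factor met on an edge belongs to a pair that is positive at both ends of the edge. So it preserves the flags there and acts trivially on their graded lines. It follows that the $F_z$ are well defined. They form a configuration whose type $\tau$ does not depend on $\cL$. Its cover $\widetilde\Gamma$ is the restriction of $\Sigma$, and $\gr$ is the restriction of $\cL$. The type $\tau$ is monotone, and hence ascending.

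Each face contains at most one branch point, so $\cL$ is determined by its restriction to $\widetilde\Gamma$. By Lemma \ref{lem:rigid}, $E$ determines the configuration. Hence $\nonab$ is injective.

The same lemma gives a homomorphism $\Aut(E)\to\Aut(\cL)$. We claim that it is injective. Suppose $1+u$ is in the kernel and $u\ne0$. Let $s>0$ be the minimum of $h_z(uv)-h_z(v)$ over all $z$ and all $v$ with $uv\ne0$. At a vertex attaining it, $u$ induces a non-zero map $\gr_j\to\gr_i$ for some pair with $f_{ij}=s$. There is an edge from this vertex along which $f_{ij}$ decreases. At an inner vertex this follows from monotonicity, and at a puncture from Definition \ref{def:exact}(3). In a basis splitting the flags on that edge, the same matrix entry of $u$ gives a value smaller than $s$ at the other end. This proves the claim.

Let $c$ be the number of components of $\Sigma$. By \eqref{eq:euler}, $\dim\Loc^{-1}(\Sigma)=c-n^2\chi$, while $\dim\Aut(E)\le c$. So the image of $\nonab$ has dimension at least $-n^2\chi$ as a substack. The peripheral eigenvalues of $E$ are holonomies of $\cL$, and they are generically distinct because $|D|\ge2$. Hence $\nonab$ is dominant, and so birational.

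In particular $\tau$ is dominant, so it occurs on $\xi$. By Theorem \ref{thm:monotone}, the chart $\Lambda_{\tau'}$ of a standard refinement $\tau'$ is a cluster chart. The functions $cX_\gamma$, for $\gamma\in H_1(\Sigma,\Z)$, are holonomies on $\widetilde\Gamma$. So they lie in $\widehat\Lambda_{\tau'}$. They generate $\widehat K$, so by Lemma \ref{lem:sub} they make up $\widehat\Lambda_{\tau'}$. Taking invariants under $H^1(X,\C^*)$ finishes the proof.
\end{proof}

\section{WKB Spectral Networks}\label{sec:wkb}

Let $\Omega$ be the canonical bundle of $X^c$, and $\cA=\bigoplus_{k=1}^nH^0(X^c,\Omega(D)^{\otimes k})$ the Hitchin base. Following \cite{IM}, let $\cA_R^\diamondsuit$ be the open set where the discriminant has simple zeros, and where the residues of the sheets $\lambda_1,\dots,\lambda_n$ at each puncture have distinct real parts. For $a\in\cA_R^\diamondsuit$, let $\Sigma\to X$ be the spectral curve.

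An \textbf{$ij$-trajectory} is an oriented curve on which $\lambda_i-\lambda_j$ is real and positive. Choose $B_d=\{|z|\le1\}$ so small that all trajectories are transverse to the circles $|z|=r$ for $r\le2$. Order the sheets over $B_d$ so that $i$ precedes $j$ when $ij$-trajectories run inwards.

The WKB network starts with the three primary trajectories leaving each branch point. Wherever an $ij$-line meets a $jk$-line with $k\ne i$, an $ik$-line is born. If lines overlap along a segment, we regard only the ends of the overlap as joints. Lines that enter $B_d$, or are born there, never leave it.

\subsection{Measured Webs}

Let $Y$ be the closure in $\Sigma\times_X\Sigma$ of the set of pairs of distinct points. Let $\cF$ be the space of smooth real functions on $\Sigma$ that, near each ramification point, are the real part of a holomorphic function with a critical point there. For $f\in\cF$ put
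\[
r_f=\re\frac{2\,\partial f_i-2\,\partial f_j}{\lambda_i-\lambda_j}.
\]
This extends to a continuous function on $Y$. It is the derivative of $f_{ij}$ along $ij$-trajectories, parametrized by $\int(\lambda_i-\lambda_j)$.

\begin{definition}\label{def:web}
A \textbf{measured web} is a compactly supported probability measure $\mu$ on $Y$ such that $\int r_f\,d\mu=0$ for all $f\in\cF$. A point $a\in\cA_R^\diamondsuit$ is \textbf{web-free} if it has no measured web.
\end{definition}

\begin{example}
A finite web in the sense of \cite[\S3.1]{GMN} is a union of trajectories whose lift to $\Sigma$ is a closed cycle. The integral of $df$ over this cycle vanishes. So the normalized length measure $|\lambda_i-\lambda_j|$ on a finite web is a measured web. In the other direction, suppose all periods of $\lambda$ on $\Sigma$ are imaginary. Then $f=\re\int\lambda$ has $r_f=1$, so $a$ is web-free.
\end{example}

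\begin{proposition}\label{prop:duality}
The following are equivalent, and they define an open subset of $\cA_R^\diamondsuit$.
\begin{enumerate}
\item The point $a$ is web-free.
\item Some $f\in\cF$ has $r_f>0$ over $X'$.
\item Some generating function has $r_f>0$ on all of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
The part $Y'$ of $Y$ over $X'$ is compact. If (2) fails, the subspace $\{r_f\}\subset C(Y')$ misses the open cone of positive functions. By the Hahn--Banach theorem it is annihilated by a non-zero positive functional, and this gives a measured web. So (1) implies (2). Clearly (3) implies (1).

Assume (2). Near each $d$, multiply $f$ by a cutoff function that vanishes near $d$ and equals $1$ near $X'$. Then add $M\rho_i\sigma(|z|)$ to $f_i$. Here $\rho_1>\dots>\rho_n$, and $\sigma$ is smooth and non-increasing, with $\sigma(r)=3/2-r$ for $r\le5/4$ and $\sigma(r)=0$ for $r\ge2$. The added term contributes a non-negative amount to $r_f$, and a positive amount over $B_d$. So for large $M$ we have $r_f>0$ everywhere, and condition (3) of Definition \ref{def:exact} holds. Its conditions (1) and (2) follow from $r_f>0$.

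For openness, identify nearby spectral curves with $\Sigma$ by a smooth family of diffeomorphisms that match the ramification points and are holomorphic near them. Then $r_f$ varies continuously, so (2) is an open condition.
\end{proof}

\subsection{Finiteness and Exactness}

\begin{theorem}\label{thm:wkb}
Let $a$ be web-free, and suppose that no line of its WKB network runs into a branch point. Then the network is finite on $X'$, it has a non-abelianization map, and it is exact. Hence Theorem \ref{thm:exact} applies to it.
\end{theorem}

A line running into a branch point, together with its ancestors, lifts to a relative cycle with ends over the branch points and with positive real period. There are countably many classes of such cycles. So the supposition holds for $e^{i\vartheta}a$, for all but countably many $\vartheta$.

\begin{proof}
Take $f$ as in Proposition \ref{prop:duality}(3). Define the \emph{value} at a point of an $ij$-line to be $f_{ij}$. It starts at zero on a primary line and increases along every line. At a birth, the values of the two parent lines add. So values are positive, which is exactness. On $X'$ values are bounded above, and they increase at a rate bounded below. So each line meets $X'$ in a compact real analytic arc, and each generation of lines is finite on $X'$.

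We now bound the number of generations. Around each branch point $p$, choose small concentric discs $O_p\subset O'_p$ in a coordinate in which the primary lines are straight rays. Let $1,2$ be the sheets that meet at $p$. We take the discs so small that, for each other sheet $k$, the $1k$- and $2k$-trajectories in $O'_p$ stay within $10^\circ$ of one direction. Call the initial segments of the primary lines inside the discs $O_p$ \emph{short}. Short segments do not cross each other. So by induction there is an $\epsilon>0$ such that the value is at least $\epsilon$ at every other point of every line.

A line of generation $m$ is the last in a chain of $m$ births, in which each line is born from the previous one and a partner. The chain traces out a path. The length of this path is bounded, and so is the number of births whose partner is not short. Hence the path is cut into a bounded number of pieces, each of which either contains no births, or lies in some $O'_p$ and has only short partners.

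On a piece of the second kind the label alternates between $1k$ and $2k$, or between $k1$ and $k2$. So its direction varies by at most $20^\circ$. Two consecutive births cannot lie on the same ray, since a ray changes the label in one direction only. Going from one ray to a second, and then on to a ray other than the second, requires a turn of at least $60^\circ$. So the piece contains at most two births. Thus $m$ is bounded, and the network is finite on $X'$.

It remains to assign Stokes factors. Merge overlapping lines with the same label, and push other overlapping lines slightly apart between joints. The initial segments of the primary lines get the factors of \cite[\S5.3.1]{IM}, which cancel the monodromy at the branch points. At a joint all labels have positive value, so the monodromy around it is unitriangular. The set of outgoing labels contains the incoming ones and is closed under births. The $ik$ entry of the monodromy is, up to sign, the coefficient of the outgoing $ik$-line, plus a polynomial in the incoming $ik$ coefficient and in coefficients of lines of smaller value. So we can solve uniquely for the coefficients, by induction on the value at the start of each segment. For a basic network these are the factors of \cite{IM}, by uniqueness.
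\end{proof}

\subsection{The Size of the Web-Free Locus}

\begin{proposition}\label{prop:nonempty}
Web-free points exist for every $n$ and $X$.
\end{proposition}

\begin{proof}
We construct a nodal curve with a suitable function, and then smooth it.

Since $|D|\ge2$, the bundle $\Omega(D)$ has no base points. Choose sections $\omega_1,\dots,\omega_n$ with simple, pairwise disjoint zeros lying in $X$. Let $Q$ be the set of all these zeros. Rotate each $\omega_k$ by a generic phase. Then its residues are not imaginary, and no horizontal trajectory of $\omega_k$ runs from $Q$ to $Q$. The trajectories through $Q$ cut $X$ into finitely many infinite strips, with one point of $Q$ on each boundary line \cite[\S\S9--11]{Str}.

On a strip, write $\omega_k=d(u+iv)$ and put $\varphi_k=u-\beta(v)$. Here $\beta$ is smooth, and near each boundary line it equals the $u$-coordinate of the point of $Q$ on that line. These functions glue to a smooth function $\varphi_k$ on $X$ with $\re(2\,\partial\varphi_k/\omega_k)=1$. Near each $q\in Q$ we have $\varphi_k=\re\int_q\omega_k$.

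For large $R$, let $a_0$ be the union of the sheets $\lambda_k=R^k\omega_k$, and put $f_k=R^k\varphi_k$. On a fixed neighbourhood of $Q$ we have $r_f=1$. On the rest of $X'$, $r_f\to1$ uniformly as $R\to\infty$.

Near a zero $q$ of $\omega_l$, the sheet $l$ meets each sheet $k<l$ in one node, at distance $O(R^{k-l})$ from $q$. These are all the singularities of $a_0$, and they lie over distinct points. At such a node $f_l-f_k=O(R^{2k-l})$. Add this constant to $f_k$ near $q$, using a fixed bump function equal to $1$ near $q$. This changes $\varphi_k$ by $O(1/R)$ in $C^1$. Fix $R$ large. Then $f$ is continuous on the nodal curve, $df=\re\lambda$ over a neighbourhood of each node, and $r_f>0$ over $X'$.

Choose disjoint small discs around the images of the nodes. For a node $p$ between sheets $k$ and $l$, and for $a$ near $a_0$, let $Z_p(a)$ be the integral of $\lambda_k-\lambda_l$ around the corresponding disc. Consider the deformation
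\[
\big((\lambda-\lambda_k)(\lambda-\lambda_l)+s\big)\prod_{m\ne k,l}(\lambda-\lambda_m),\qquad s\in H^0(X^c,\Omega(D)^{\otimes2}).
\]
It keeps $Z_p=0$ at the nodes of all other pairs. At a node of the pair $k,l$, the derivative of $Z_p$ is a non-zero multiple of $s(p)$. Since $H^1(X^c,\Omega(D))=0$, the values of $s$ at the zeros of $\lambda_k-\lambda_l$ are arbitrary. So $(Z_p)_p$ is a submersion at $a_0$.

Choose $a$ close to $a_0$ with every $Z_p(a)$ imaginary and non-zero. Then $a\in\cA_R^\diamondsuit$, and $\re\lambda$ is exact over each of the small discs. As $f$ is continuous at the nodes, its primitives can be chosen $C^1$-close to $f$ near the boundaries of these discs. Patching them to $f$ gives a function satisfying Proposition \ref{prop:duality}(2).
\end{proof}

\begin{remark}
For $n=2$, apply the construction on strips to the form $\lambda_1-\lambda_2$. It shows that a curve without saddle connections is web-free. Conversely, a saddle connection is a finite web.
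\end{remark}

\begin{proposition}\label{prop:notdense}
Let $n\ge3$, and let $X^c$ have genus at least two. There is a non-empty open subset of $\cA_R^\diamondsuit$ on which the WKB network contains an oriented cycle, and a chain of births of infinite length in a compact subset of $X$. No point of it is web-free, and none has a basic WKB network in the sense of \cite{IM}.
\end{proposition}

\begin{proof}
Take $a_0\in\cA$ without poles, whose discriminant has simple zeros, all in $X$. Its spectral curve is connected and simply branched, so its monodromy group is $S_n$. Hence the compactification of $Y$ is connected, and $\lambda_i-\lambda_j$ is a holomorphic form on it. After a generic rotation, the primary lines avoid the punctures and branch points, and they are dense in $Y$ \cite[\S11]{Str}.

The ratio $(\lambda_1-\lambda_2)/(\lambda_1-\lambda_3)$ is not constant. So there is a small disc $O\subset X$ over which $\lambda_1,\lambda_2,\lambda_3$ are nearly constant and not collinear. Given $\epsilon>0$, compact initial segments of the primary lines cross $O$ $\epsilon$-densely with each of the six labels formed from $1,2,3$. This persists for all $a\in\cA_R^\diamondsuit$ near $a_0$, and $\cA_R^\diamondsuit$ is dense in $\cA$.

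For small $\epsilon$, lines labelled $12,23,21,32$ bound an oriented parallelogram. So the network is not basic. Moreover a line with any of the six labels produces a line with any other, by at most three births with primary partners, within distance $O(\epsilon)$. The six directions positively span the plane. So we can steer a chain of births to have infinite length and stay in $O$. If $r_f$ were positive, the value along this chain would be unbounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANXZ} A. Alekseev, A. Neitzke, X. Xu and Y. Zhou, \emph{WKB asymptotics of Stokes matrices, spectral curves and rhombus inequalities}, arXiv:2403.17906.

\bibitem{CGGLSS} R. Casals, E. Gorsky, M. Gorsky, I. Le, L. Shen and J. Simental, \emph{Cluster structures on braid varieties}, J. Amer. Math. Soc. \textbf{38} (2025).

\bibitem{CGGS} R. Casals, E. Gorsky, M. Gorsky and J. Simental, \emph{Algebraic weaves and braid varieties}, arXiv:2012.06931.

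\bibitem{CL} R. Casals and W. Li, \emph{Conjugate fillings and Legendrian weaves}, arXiv:2210.02039.

\bibitem{CN} R. Casals and Y. J. Nho, \emph{Spectral networks and Betti Lagrangians}, arXiv:2504.08144.

\bibitem{CZ} R. Casals and E. Zaslow, \emph{Legendrian weaves: $N$-graph calculus, flag moduli and applications}, Geom. Topol. \textbf{26} (2022).

\bibitem{FG} V. Fock and A. Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES \textbf{103} (2006), 1--211.

\bibitem{GMNwkb} D. Gaiotto, G. Moore and A. Neitzke, \emph{Wall-crossing, Hitchin systems, and the WKB approximation}, Adv. Math. \textbf{234} (2013), 239--403.

\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks}, Ann. Henri Poincar\'e \textbf{14} (2013), 1643--1731.

\bibitem{GMNsnakes} D. Gaiotto, G. Moore and A. Neitzke, \emph{Spectral networks and snakes}, Ann. Henri Poincar\'e \textbf{15} (2014), 61--141.

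\bibitem{wild} D. Galakhov, P. Longhi, T. Mainiero, G. Moore and A. Neitzke, \emph{Wild wall crossing and BPS giants}, J. High Energy Phys. (2013), no. 11, 046.

\bibitem{GI} O. Goldman and N. Iwahori, \emph{The space of $\mathfrak p$-adic norms}, Acta Math. \textbf{109} (1963), 137--177.

\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \emph{Birational geometry of cluster algebras}, Algebr. Geom. \textbf{2} (2015), 137--175.

\bibitem{Hat} A. Hatcher, \emph{On triangulations of surfaces}, Topology Appl. \textbf{40} (1991), 189--194.

\bibitem{HN} L. Hollands and A. Neitzke, \emph{Spectral networks and Fenchel--Nielsen coordinates}, Lett. Math. Phys. \textbf{106} (2016), 811--877.

\bibitem{IM} M. Ionita and B. Morrissey, \emph{Spectral networks and non-abelianization}, arXiv:2103.12285.

\bibitem{KS} R. Kenyon and S. Sheffield, \emph{Dimers, tilings and trees}, J. Combin. Theory Ser. B \textbf{92} (2004), 295--317.

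\bibitem{Kuw} T. Kuwagaki, \emph{On the generic existence of WKB spectral networks/Stokes graphs}, arXiv:2408.05399.

\bibitem{Mat} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.

\bibitem{Shen} L. Shen, \emph{Duals of semisimple Poisson--Lie groups and cluster theory of moduli spaces of $G$-local systems}, Int. Math. Res. Not. (2022), arXiv:2003.07901.

\bibitem{Str} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{Sul} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem{Tut} W. T. Tutte, \emph{How to draw a graph}, Proc. London Math. Soc. \textbf{13} (1963), 743--767.

\end{thebibliography}

\end{document}
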